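\documentclass[11pt,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\C{\mathbb C}
\newcommand\rep{\mathcal R}
\newcommand\HH{\mathcal H}
\newcommand\CC{\mathcal C}
\newcommand\s{\mathfrak s}
\newcommand\one{\mathbf 1}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\title{Quantum subgroups of the 2-cocycle deformations of compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the compact quantum subgroups of $G^\sigma$, for every compact Lie group $G$ and every unitary 2-cocycle $\sigma$. They correspond to triples formed by a Poisson subgroup of $G$, a finite normal subgroup of it, and an action on a twisted group algebra. The cocycle need not come from an abelian subgroup. The theorem of Bichon and Yuncken on $SU_{-1}(3)$ is a special case.
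\end{abstract}

\maketitle

\section{Introduction}

Twisting a compact group by a 2-cocycle preserves its tensor category of representations, but it destroys some subgroups and creates others. Finding the quantum subgroups is therefore a real problem even for these nearly classical quantum groups. Earlier work on this and related questions includes the following.

\begin{enumerate}
\item Podle\'s \cite{po} treated $SU_q(2)$, including $q=-1$. For quantum groups at roots of unity, see M\"uller \cite{mu}, Andruskiewitsch and Garc\'ia \cite{ag}, and Garc\'ia and Vallejos \cite{gv}.
\item Banica and Bichon \cite{bb} listed the quantum subgroups of $SO_{-1}(3)$.
\item Bichon and Yuncken \cite{by} proved that a non-classical quantum subgroup of $SU_{-1}(3)$ is a twist $K_{-1}$ of a subgroup of $SU(3)$, or embeds in $U_{-1}(2)$. For cocycles on finite abelian subgroups, they gave a sufficient condition for a quantum subgroup to be a twist.
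\item Bichon, Neshveyev and Yamashita \cite{bny} treated the graded twistings of compact groups by cyclic groups of prime order.
\item For finite groups, data similar to the triples below appear in Davydov's classification of commutative algebras in Drinfeld centres \cite{da}, and in the classifications of fusion subcategories in \cite{nnw,gj}.
\end{enumerate}

We solve the problem for all compact Lie groups and all unitary 2-cocycles, that is, for all compact quantum groups monoidally equivalent to a compact Lie group.

Let $\rep(G)$ be the Hopf algebra of representative functions on $G$. A \textbf{twisting datum} $(F,\psi,T,\theta)$ in $G$ consists of:
\begin{itemize}
\item a finite subgroup $F$, and a unitary 2-cocycle $\psi$ on $\rep(F)$ such that the one-sided twist $M$ of $\rep(F)$ is a full matrix algebra;
\item a torus $T$ normalized by $F$, and an $F$-invariant alternating bi-additive form $\theta:\widehat T\times\widehat T\to\mathbb R$ whose values generate a group containing no non-zero rational number.
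\end{itemize}
We also view $\theta$ as an element of $\Lambda^2\Lie T$. A datum defines a 2-cocycle on $\rep(G)$, see Section 2.3. The group $F$ acts on $M$ by inner automorphisms $\Ad w_s$, and the unitaries $w_s$ form a basis of $M$. For a subgroup $N\subset F$, let $M_N$ be the span of the $w_s$, $s\in N$.

\begin{theorem}\label{main}
Let $G$ be a compact Lie group and let $\sigma$ be any unitary 2-cocycle on $\rep(G)$. Then $\sigma$ is cohomologous to the cocycle of a twisting datum $(F,\psi,T,\theta)$, and the compact quantum subgroups of $G^\sigma$ are in bijection with the triples $(K,N,\beta)$ where
\begin{enumerate}
\item $K$ is a closed subgroup of $G$ containing $F$, such that
\begin{equation}\label{P}
\theta-\Ad_k\theta\in\Lambda^2\Lie K\quad\text{for all }k\in K;
\end{equation}
\item $N$ is a subgroup of $F$ which is normal in $K$;
\item $\beta$ is a continuous action of $K$ on the $*$-algebra $M_N$, with $\beta_s=\Ad w_s$ for $s\in F$ and $\beta_k(w_s)\in\C w_{ksk^{-1}}$ for $k\in K$, $s\in N$.
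\end{enumerate}
The quantum subgroup $H=H(K,N,\beta)$ is contained in $H(K',N',\beta')$ if and only if $K\subset K'$, $N'\subset N$, and $\beta,\beta'$ agree on $K\times M_{N'}$. For finite-dimensional $G$-modules $X,Y$,
\[
\dim\Hom_H(X,Y)=\dim\Hom_K(X,Y\otimes M_N).
\]
\end{theorem}

The main point is that nothing is assumed about $\sigma$. The group $F$ may be any finite group of central type, abelian or not, and it may act non-trivially on $T$. As in \cite{by}, the answer is given in terms of the closed subgroups of $G$. Non-unitary cocycles and quotients without $*$-structure are not considered.

Bichon and Yuncken noticed that the irreducible quantum subgroups of $SU_{-1}(3)$ have a symmetric representation category. Their theorem and this observation extend as follows.

\begin{corollary}\label{odd}
Let $n$ be odd and let $H$ be a compact quantum subgroup of $SU_{-1}(n)$.
\begin{enumerate}
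\item If $n$ is prime and $H$ is non-classical, then either $H=K_{-1}$ for a closed subgroup $K$ containing the diagonal sign matrices of $SU(n)$, or $H$ preserves a proper non-zero coordinate subspace of $\C^n$.
\item If $H$ acts irreducibly on $\C^n$, then $H$ is a 2-cocycle deformation of a compact group.
\end{enumerate}
\end{corollary}

For $n=3$, the first assertion and \cite[Lemma 2.5]{by} give the main theorem of \cite{by}.

The method of \cite{by} needs fusion rules for the representations of $C(G^\sigma)$. We avoid them in two ways. When $\theta=0$, we work with subalgebras of the Galois object. In general, we show that a tracial state cannot distinguish the product twisted by $(\psi,\theta)$ from the product twisted by $\psi$ alone.

Section 2 fixes the notation. Section 3 puts the cocycle in normal form. This is only a tool here, but we have no published proof to quote (the algebraic version of its main step is stated as a question in \cite{ge}), so we prove it in full. Section 4 treats the case $\theta=0$, Section 5 proves Theorem \ref{main}, and Section 6 proves Corollary \ref{odd}.

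\section{Preliminaries}

We use Sweedler's notation $\Delta(x)=x_1\otimes x_2$ and put $e(t)=\exp(2\pi it)$. Subalgebras are unital, and $G^0$ is the identity component of $G$.

\subsection{Quantum subgroups}
Let $Q$ be the Hopf $*$-algebra of a compact quantum group. A quantum subgroup is a Hopf $*$-ideal $I$ of $Q$. If $\pi$ is the quotient map, put
\[
B_I=\{x\in Q:\pi(x_1)\otimes x_2=1\otimes x\}.
\]
This definition does not involve the product of $Q$. The following result is standard, see \cite{ta} and \cite[Section 3]{ny1}.

\begin{theorem}\label{tak}
The map $I\mapsto B_I$ is an inclusion-preserving bijection from the Hopf $*$-ideals of $Q$ onto the $*$-subalgebras $B$ such that $\Delta(B)\subset B\otimes Q$ and $S(x_1)bx_2\in B$ for $b\in B$, $x\in Q$. Its inverse is $B\mapsto B^+Q$, where $B^+=B\cap\ker\varepsilon$.
\end{theorem}

All our compact quantum groups are of Kac type. The Haar state of $Q/I$ is then a faithful trace. Viewing it as a tracial state $h$ on $Q$, we have
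\begin{equation}\label{rad}
I=\{x\in Q: h(xy)=0\text{ for all }y\in Q\}.
\end{equation}

\subsection{Cocycles and Galois algebras}
From now on $G$ is a compact Lie group and $Q=\rep(G)$. For a closed subgroup $K$, we write $I_K$ for the functions in $Q$ vanishing on $K$. A unitary 2-cocycle $\sigma$ on $Q$ (see \cite[Section 3]{by}) defines two products on $Q$:
\[
x\circ y=\sigma(x_1,y_1)x_2y_2,\qquad x\cdot_\sigma y=(x_1\circ y_1)\,\sigma^{-1}(x_2,y_2).
\]
The first gives a $*$-algebra $A_\sigma$, on which $G$ acts by right translations. The second gives the Hopf $*$-algebra $Q^\sigma=\rep(G^\sigma)$. In both, the involution is the one that keeps every unitary matrix representation $u=(u_{ij})$ of $G$ unitary.

A \textbf{Galois algebra} of $G$ is the algebra of $G$-finite vectors of an ergodic action of full multiplicity on a von Neumann algebra. We use the following facts from \cite{w1,w2,bdv}.
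\begin{enumerate}
\item[(G1)] The map $\sigma\mapsto A_\sigma$ is a bijection from cohomology classes of unitary 2-cocycles onto isomorphism classes of Galois algebras. Cohomologous cocycles give isomorphic quantum groups.
\item[(G2)] If $\sigma$ comes from a closed subgroup $L$, with Galois algebra $A'$, then $x\mapsto(g\mapsto x(\,\cdot\,g)|_L)$ identifies $A_\sigma$ with $\Ind_L^GA'$, the algebra of $G$-finite functions $f:G\to A'$ such that $f(lg)=l\cdot f(g)$. Every Galois algebra is induced from one with trivial centre, and its centre is then $\rep(L\backslash G)$.
\item[(G3)] For a Galois algebra $A$, the formula $\omega(X)=(X\otimes A)^G$ defines a dimension-preserving unitary tensor functor from $\Rep G$ to Hilbert spaces. The multiplication map $\omega(X)\otimes A\to X\otimes A$ is bijective.
\end{enumerate}

Call a $G$-stable $*$-subalgebra $B\subset A_\sigma$ \textbf{normal} if, for every unitary matrix representation $u$ and every $b\in B$, the matrix $u^*(1\otimes b)u$, computed in $A_\sigma$, has entries in $B$.

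\begin{lemma}\label{normal}
The spaces $B_I$, for $I$ a Hopf $*$-ideal of $Q^\sigma$, are exactly the normal subalgebras of $A_\sigma$.
\end{lemma}

\begin{proof}
A subspace $B$ is $G$-stable if and only if $\Delta(B)\subset B\otimes Q$. The two products differ by an invertible functional applied to the last leg of the coproduct, and so do the two involutions. Hence such a $B$ is a $*$-subalgebra of $A_\sigma$ if and only if it is one of $Q^\sigma$.

Since $u$ is unitary, the remaining condition says, in either algebra, that the span of the columns $(bu_{ij})_i$ lies in the span of the columns $(u_{ij}b)_i$, where $b\in B$ and $j$ vary. By the formula relating $\circ$ and $\cdot_\sigma$, each of these spans is the same for both products.
\end{proof}

Let $Z$ be a normal torus of $G$. A Galois algebra $A$ is graded by the weights $\lambda\in\widehat Z$, and $A_0$ is a Galois algebra of $G/Z$. A column of a suitable $u$ gives elements $a_i\in A_\lambda$ with $\sum a_i^*a_i=1$. So the grading is strong, and each $A_\lambda$ is an invertible $A_0$-bimodule. For $z$ central in $A_0$, the element $z^\lambda=\sum a_i^*za_i$ is the unique element of $A_0$ with $za=az^\lambda$ for all $a\in A_\lambda$. This is the \textbf{Miyashita action} of $\widehat Z$ by $*$-automorphisms on the centre of $A_0$.

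\subsection{Twisting data}
Let $(F,\psi,T,\theta)$ be a twisting datum. The Galois algebra $M$ of $\psi$ is the regular representation of $F$, and the character of $\Ad w_s$ is $|\mathrm{Tr}\,w_s|^2$. So $w_s$ has trace zero for $s\ne1$. As $w_sw_t\in\C w_{st}$, the $w_s$ form an orthonormal basis of $M$ for the normalized trace $\tr$. We take $w_1=1$.

The bicharacter $e(\theta(\cdot,\cdot))$ is a cocycle $\sigma_\theta$ on $\rep(T)=\C\widehat T$, and $Q^\theta=Q^{\sigma_\theta}$ is Rieffel's deformation \cite{ri}. Grade $Q$ by $\widehat T\times\widehat T$ using left and right translations. For $a,b$ of degrees $\alpha=(\lambda,\mu)$ and $\alpha'=(\lambda',\mu')$, the product of $Q^\theta$ is
\[
a\times b=e(\Theta(\alpha,\alpha'))\,ab,\qquad \Theta(\alpha,\alpha')=\theta(\lambda,\lambda')-\theta(\mu,\mu').
\]
The antipode and the involution are unchanged.

If a closed subgroup $L$ normalizes $T$ and preserves $\theta$, then $a\times b=ab$ on $L$. Thus restriction $Q^\theta\to\rep(F)$ is a Hopf $*$-algebra map, and $\psi$ is a cocycle on $Q^\theta$. The \textbf{cocycle of the datum} is the convolution $\sigma=\psi*\sigma_\theta$, so that $Q^\sigma=(Q^\theta)^\psi$.

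Two consequences will be used repeatedly. First, $Q^\sigma$ and $Q^\psi$ have the same coalgebra, unit, antipode and involution. Second, $\cdot_\sigma$ is obtained from $\times$, and $\cdot_\psi$ from the pointwise product, by applying to the two factors the same invertible linear combination of left and right translations by $F$.

\section{2-cocycles on compact Lie groups}

We obtain the normal form by reduction modulo a prime. Given an object $V$ of a symmetric tensor category, a \textbf{word} is a finite direct sum of tensor products of copies of $V$ and $V^*$. The symmetry is denoted by $c$.

In the next proof the splitting algebra is Deligne's \cite{de}, the passage to a simple quotient follows \cite{be}, and the use of Steinberg modules comes from \cite{beo,ceh}.

\begin{lemma}\label{charp}
Let $k=\overline{\mathbb F}_p$ with $p>n+1$. Let $(\HH,r)$ be a cotriangular Hopf algebra over $k$ with $r$ non-degenerate, and let $\CC$ be its category of finite-dimensional comodules. Suppose that $\HH$ is generated by the coefficients of $V$ and $V^*$, where $V\in\CC$ has categorical dimension $n$. Suppose also that the exterior powers $\Lambda^iV$, formed in $\CC$, have dimension $\binom ni$ over $k$ for $i\le n+1$.

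Then there is a finite subgroup scheme $\Sigma\subset GL_n$ and a dimension-preserving symmetric tensor equivalence $\CC\simeq\Rep\Sigma$ sending $V$ to $k^n$.
\end{lemma}

\begin{proof}
The map $kS_d\to\End_{GL_n}((k^n)^{\otimes d})$ is onto, and its kernel is generated by the antisymmetrizer on $n+1$ letters \cite{dp}. Since $p>n$, the direct summands of the words in $k^n$ are the tilting modules of $GL_n$; see \cite[II.E]{ja} for their properties. Hence there is a symmetric monoidal functor $\Psi$ from tilting modules to $\CC$ with $\Psi(k^n)=V$. Tilting modules are determined by their characters, and the character ring is generated by the exterior powers and $\det^{-1}$. So $\Psi$ preserves dimensions.

Let $O$ be the universal commutative algebra in the ind-completion of $\CC$ equipped with an isomorphism $V\otimes O\simeq O^n$. It is the quotient of the tensor algebra of $V^{\oplus n}\oplus(V^*)^{\oplus n}$ by relations that only involve the symmetry and the duality maps. We claim that $O\neq0$.

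Let $\iota:\one\to Y$ be the unit of a truncation of the analogous tensor algebra in $\Rep GL_n$. Let $f:Y'\to Y$ be the map of words given by the multiples of the relations that fit in this truncation. We must show that $\Psi(\iota)$ does not factor through the image of $\Psi(f)$. In $\Rep GL_n$ the universal algebra maps to $k[GL_n]$, so $\one\to\operatorname{coker}f$ is injective. Any finite-dimensional module becomes tilting after tensoring with a large enough Steinberg module $\mathrm{St}$, and short exact sequences of tilting modules split. So there is $g:\mathrm{St}\otimes Y\to\mathrm{St}$ with
\[
g(1\otimes f)=0,\qquad g(1\otimes\iota)=1.
\]
Applying $\Psi$ proves the claim, because $\Psi(\mathrm{St})\ne0$.

Let $O'$ be the quotient of $O$ by a maximal ideal. It is a simple module over itself. Every $X\in\CC$ is a subquotient of a word, so $X\otimes O'$ is free of finite rank. Thus $X\mapsto\Hom(\one,X\otimes O')$ is a symmetric fibre functor over the field $\Hom(\one,O')$. By \cite[6.20]{de} there is one over $k$. So $\CC\simeq\Rep\Sigma$ for a closed subgroup scheme $\Sigma\subset GL_n$, with $V$ going to $k^n$. The exact functor $\Rep GL_n\to\CC$ so obtained preserves dimensions, again because it does so on exterior powers.

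It remains to show that $\Sigma$ is finite. Let $V^{(j)}$ be the image of the $S_{p^j}$-invariants of $V^{\otimes p^j}$ in the coinvariants. In $\Rep\Sigma$ this is the $j$-th Frobenius twist of $k^n$, so the comodule $V^{(j)}$ has dimension $n$. The symmetries among $V$ and $V^*$ are matrices over a finite field $k_0$. Hence the space $V^{(j)}$ and its symmetries with $V$ and $V^*$ are defined over $k_0$.

There are finitely many matrices of a given size over $k_0$. So for some $j<l$ there is a linear isomorphism $V^{(j)}\to V^{(l)}$ intertwining these symmetries. It commutes with all the functionals $r(\cdot,y)$, $y\in\HH$, and so is a comodule map, since $r$ is non-degenerate. Therefore, on $\Sigma$, the $p^l$-th power of each matrix entry is a linear combination of $p^j$-th powers of entries. This forces $\Sigma$ to be finite.

Finally, the dimension functions of $\CC$ and of $\Rep\Sigma$ agree, since both are the Frobenius--Perron dimension \cite{egno}.
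\end{proof}

\begin{proposition}\label{abelian}
If $G$ has a Galois algebra $A$ with trivial centre, then $G^0$ is abelian.
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to the semisimple case.}
Let $Z$ be the identity component of the centre of $G^0$, and consider the Miyashita action of $\widehat Z$ on the centre of $A_0$. Its fixed points are central in $A$, hence scalar. The action is isometric and commutes with $G^0$, whose isotypic components are finite-dimensional. So it is diagonalizable.

If $z,z'$ are non-zero vectors in the same eigenspace, then $z^*z$ and $z^*z'$ are scalars, so $z'\in\C z$. The connected semisimple group $G^0/Z$ acts trivially on these lines, hence on the centre of $A_0$. By (G2), an open subgroup of $G/Z$ has a Galois algebra with trivial centre. It therefore suffices to reach a contradiction when $G^0$ is semisimple and non-trivial, which we now assume.

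\emph{Step 2: two facts over $\C$.}
Let $V$ be a faithful $G$-module of dimension $n$, put $U=V\oplus V^*$, and let $\omega$ be as in (G3). For a $G$-module $X$, let $\mathcal A(X)\subset\End\omega(X)$ be the algebra generated by the coefficients of $\omega(c_{X,U})$ with respect to a basis of $\omega(U)$. It is a $*$-algebra, since the adjoint of a unitary matrix is a polynomial in that matrix.

An operator on $\omega(X)$ is the multiplication by an element of $(\End X\otimes A)^G$. It commutes with $\mathcal A(X)$ exactly when the entries of this element commute with those of the vectors of $\omega(U)$. The latter generate $A$, so the commutant of $\mathcal A(X)$ is $\End_G(X)$. Hence, for pairwise non-isomorphic irreducible modules $X_i$,
\begin{equation}\label{dense}
\mathcal A\Big(\bigoplus X_i\Big)=\bigoplus\End\omega(X_i).
\end{equation}

Decompose the complexified Lie algebra $\mathfrak g\subset V\otimes V^*$ into irreducible $G$-modules $\s_1,\dots,\s_m$. These are semisimple ideals, and they are pairwise non-isomorphic as $G$-modules. Let $\s$ be one of them. The action maps $a_X:\s\otimes X\to X$ satisfy
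\begin{equation}\label{leib}
a_{X\otimes Y}=a_X\otimes1+(1\otimes a_Y)(c_{\s,X}\otimes1).
\end{equation}
We claim that no linear form $\xi$ on $\omega(\s)$ satisfies
\begin{equation}\label{inner}
\omega(a_V)=(1\otimes\xi)\,\omega(c_{\s,V})-\xi\otimes1.
\end{equation}
Indeed, by \eqref{leib} the same identity would hold for every $V^{\otimes d}$. Since $\omega$ is unitary, this would give $\|a_{V^{\otimes d}}\|\le2\|\xi\|$. But these norms grow linearly in $d$.

\emph{Step 3: reduction modulo $p$.}
By Jordan's theorem, there is a constant $J$ such that every finite subgroup of $GL_n(\C)$ has an abelian subgroup of index at most $J$. Choose an irreducible summand $X_0$ of a word with $\dim X_0>\max(J,n^2)$. Since the complexification of $G$ is reductive, some word contains a $G$-invariant vector $t$ whose annihilator in $V\otimes V^*$ is $\mathfrak g$. Consider the following finite list of $G$-maps between words:
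\begin{itemize}
\item the duality maps and the symmetries of $V$ and $V^*$;
\item the orthogonal projections $e_0,e_1,\dots,e_m$ onto $X_0,\s_1,\dots,\s_m$;
\item the vector $t$, and a map $\nu$ with $\nu(x\cdot t)=x-\sum_{i\ge1}e_i(x)$ for $x\in V\otimes V^*$;
\item the Casimir tensors in $\s_i\otimes\s_i$, normalized to act as the identity on $\s_i$.
\end{itemize}
Fix bases of $\omega(V)$ and $\omega(V^*)$. Let $D\subset\C$ be a finitely generated ring containing $1/(n+1)!$ and the matrix entries of the images of these maps under $\omega$. Enlarge $D$ in two ways. First, invert a non-zero minor which witnesses the dimension of the algebra \eqref{dense} for $X_0\oplus\s_1\oplus\dots\oplus\s_m$. Second, for each $i\geq1$, view \eqref{inner}, composed with $\omega(e_i)\otimes1$, as a linear system over $D$ for a form $\xi$ on $\omega(V\otimes V^*)$. Adjoin the coefficients of a combination of its equations which reads $0=1$.

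Choose a homomorphism $D\to k=\overline{\mathbb F}_p$; then $p>n+1$. The words, with the $G$-maps whose matrices lie over $D$, form a rigid symmetric monoidal category. Reduction of matrices is a monoidal functor from it to vector spaces over $k$. Tannaka reconstruction \cite{sc} gives a cotriangular Hopf algebra. The radical of its form $r$ is a Hopf ideal (compare \cite{eg}); let $\HH$ be the quotient. We denote reductions by a bar. They are maps of $\HH$-comodules, and reduction preserves the rank of an idempotent.

Lemma \ref{charp} applies and gives $\CC\simeq\Rep\Sigma$ with $\Sigma\subset GL_n$ finite. In particular $\HH$ is finite-dimensional. By the choice of $D$, the comodules $\bar X_0,\bar\s_1,\dots,\bar\s_m$ are simple and pairwise non-isomorphic, and the reductions of \eqref{inner} have no solution.

\emph{Step 4: $\Lie\Sigma=0$.}
In $\Rep\Sigma$ we have $\bar V\otimes\bar V^*=\mathfrak{gl}_n$. Its bracket and its actions on words are built from symmetry and duality, so they are the reductions of those over $\C$. The submodule $\Lie\Sigma$ kills $\bar t$, and so lies in $\bigoplus\bar\s_i$. If it is non-zero, it contains some $\bar\s=\bar\s_i$. Then $\bar\s$ acts on every $X\in\CC$ by natural maps $a_X$ satisfying \eqref{leib}.

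A right $\HH$-module structure on a space $Y$ is the same as a natural family of linear maps $\rho_X:Y\otimes X\to X\otimes Y$, $X\in\CC$, with $\rho_\one=1$ and $\rho_{X\otimes X'}=(1\otimes\rho_{X'})(\rho_X\otimes1)$. A comodule $Y$ becomes a module through $\rho_X=c_{Y,X}$. As $r$ is non-degenerate and $\HH$ is finite-dimensional, this identifies $\CC$ with the category of finite-dimensional $\HH$-modules.

By \eqref{leib}, the formulas
\[
\rho_X(y\otimes x)=c(y\otimes x)+a_X(y\otimes x)\otimes1\quad(y\in\bar\s),\qquad \rho_X(1\otimes x)=x\otimes1
\]
make $\bar\s\oplus k$ an $\HH$-module, which is an extension of $\bar\s$ by $k$. It corresponds to an extension in $\Rep\Sigma$. The Casimir tensor defines a natural endomorphism of $\Sigma$-modules which is $1$ on $\bar\s$ and $0$ on $k$, so the extension splits. A splitting $y\mapsto y+\xi(y)$ gives a solution of the reduction of \eqref{inner}. This is impossible, so $\Lie\Sigma=0$.

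\emph{Step 5: conclusion.}
Now $\Sigma$ is an ordinary finite group, and $\HH^*$ is a Drinfeld twist of $k\Sigma$. A twist of a finite-dimensional cosemisimple unimodular Hopf algebra is cosemisimple \cite[Corollary 3.6]{aegn}, so the algebra $\HH$ is semisimple. By the identification in Step 4, $\Rep\Sigma$ is semisimple, and $p$ does not divide $|\Sigma|$. The representations of $\Sigma$ therefore lift to characteristic zero, and Jordan's theorem bounds the dimension of the simple ones by $J$. This contradicts the simplicity of $\bar X_0$.
\end{proof}

For finite groups the next statement is due to Movshev \cite{mo} and Wassermann \cite{w2}. Hopf 2-cocycles on finite extensions of complex tori are studied in \cite{ge}.

\begin{proposition}\label{form}
Every unitary 2-cocycle on $\rep(G)$ is cohomologous to the cocycle of a twisting datum.
\end{proposition}

\begin{proof}
By (G2) we may replace $G$ by a closed subgroup and assume that $A=A_\sigma$ has trivial centre. Then $T=G^0$ is a torus, by Proposition \ref{abelian}. Grade $A$ by $\widehat T$. The algebra $A_0$ is a finite-dimensional $\mathrm C^*$-algebra, so the kernel $\Lambda$ of the Miyashita action is a $G$-stable subgroup of finite index in $\widehat T$.

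For $\lambda\in\Lambda$, the invertible bimodule $A_\lambda$ is isomorphic to $A_0$. So it contains a unitary $v_\lambda$ commuting with $A_0$, unique up to a central unitary of $A_0$. On each $A_\mu$, the map $\Ad v_\lambda$ is a bimodule automorphism, hence the multiplication by a central element of $A_0$. These automorphisms commute with each other. Therefore $\kappa(\lambda,\mu)=v_\lambda v_\mu v_\lambda^*v_\mu^*$ is central in $A$, hence scalar, and $\kappa$ is a $G$-invariant alternating bicharacter of $\Lambda$.

Choose a $\mathbb Q$-linear decomposition $\mathbb R=\mathbb Q\oplus\mathbb I$. It splits the circle group, so we can write uniquely $\kappa=\kappa_0\,e(2\theta)$, where $\kappa_0$ has finite order and $\theta$ has values in $\mathbb I$. The form $\theta$ is alternating and $G$-invariant, and it extends uniquely to an $\mathbb I$-valued form on $\widehat T$.

By Section 2.3 we have $Q^\theta=Q$. So for any cocycle $\sigma'$, the convolutions $\sigma'*\sigma_{\pm\theta}$ are cocycles. Their Galois algebras are obtained by multiplying the product of $A_{\sigma'}$ by $e(\pm\theta(\lambda,\mu))$ in degrees $\lambda,\mu$. In particular, this operation respects cohomology classes.

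In $A'=A_{\sigma*\sigma_{-\theta}}$ the commutators of the $v_\lambda$ are given by $\kappa_0$. Hence the $v_\lambda^{\pm1}$, for $\lambda$ in a basis of a suitable sublattice of finite index, generate a commutative algebra over which $A'$ is a free module of finite rank. So $A'$ satisfies a multilinear polynomial identity.

Write $A'\simeq\Ind_F^GM$, where $M=A_\psi$ is a Galois algebra of $F$ with trivial centre. Since $M$ is a quotient of $A'$, its von Neumann completion is a factor satisfying a polynomial identity. Thus $M$ is a matrix algebra and $F$ is finite. By (G1), $\sigma*\sigma_{-\theta}$ is cohomologous to $\psi$, and $\sigma$ to $\psi*\sigma_\theta$.
\end{proof}

\section{Deformations by a finite subgroup}

Fix a twisting datum. In this section we only use $(F,\psi)$, and a \textbf{triple} is as in Theorem \ref{main}, but without condition \eqref{P}. By (G2) we have $A_\psi=\Ind_F^GM$, and the scalar-valued functions correspond to $\rep(F\backslash G)\subset Q$. For a triple, put
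\[
B(K,N,\beta)=\Ind_K^GM_N=\{f\in A_\psi: f(g)\in M_N,\ f(kg)=\beta_kf(g)\text{ for }k\in K,\ g\in G\}.
\]

\begin{proposition}\label{finite}
The map $(K,N,\beta)\mapsto B(K,N,\beta)$ is a bijection from the triples onto the normal subalgebras of $A_\psi$.
\end{proposition}

\begin{proof}
Write $f=\sum_{s\in F}f_sw_s$ with scalar functions $f_s$. For $x\in Q$, put
\[
(f\lhd x)(g)=\sum_{s\in F}x(g^{-1}sg)f_s(g)\,w_s .
\]
A unitary representation $u$, viewed as a matrix over $A_\psi$, is the function $g\mapsto Uu(g)$. Here $U$ is a unitary matrix over $M$ with $w_sUw_s^*=Uu(s)$. Hence
\[
(Uu(g))^*\,w_s\,Uu(g)=u(g^{-1}sg)\,w_s,
\]
and the entries of $u^*(1\otimes f)u$ are the $f\lhd u_{ij}$. So a $G$-stable $*$-subalgebra is normal if and only if it is stable under $\lhd$.

The condition $\beta_k(w_s)\in\C w_{ksk^{-1}}$ shows that $B(K,N,\beta)$ is normal. Its scalar-valued elements form $\rep(K\backslash G)$, and evaluation at $1$ is a $K$-equivariant surjection onto $M_N$. So it determines the triple.

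Conversely, let $B$ be normal. A suitable polynomial $x$ in the character of a faithful representation equals $1$ at the identity and vanishes on the conjugates of $F\setminus\{1\}$. Then $f\lhd x=\tr f$. Thus the algebra $B_1$ of scalar-valued elements of $B$ contains $\tr f$ for every $f\in B$. As a $G$-stable $*$-subalgebra of $\rep(F\backslash G)$, it equals $\rep(K\backslash G)$ for a closed subgroup $K\supset F$.

For $f\in B$, the function $\tr(f^*f)$ is constant on $K$. So $f(1)=0$ implies $f|_K=0$. Therefore
\[
\beta_k(f(1))=f(k)
\]
defines a continuous action of $K$ on the $*$-algebra $E=\{f(1):f\in B\}$, and it extends the action of $F$. Since $(f\lhd x)(1)=\sum x(s)f_s(1)w_s$, the algebra $E$ is spanned by the $w_s$ that it contains. So $E=M_N$ for a subgroup $N\subset F$.

Suppose that $f(1)=w_s$. For every $x$, the function $f\lhd x-x(s)f$ vanishes at $1$, hence on $K$. It follows that the non-zero element $f(k)\in M_N$ only involves those $w_t$ with $k^{-1}tk=s$. Thus $ksk^{-1}\in N$ and $\beta_k(w_s)\in\C w_{ksk^{-1}}$. So $(K,N,\beta)$ is a triple. Applying the definition of $\beta$ to translates of $f$ gives $B\subset B(K,N,\beta)$.

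Finally, let $f'\in B(K,N,\beta)$ be orthogonal to $B$ in $L^2(G,M)$. For $f\in B$, the function $\tr(f^*f')$ lies in $\rep(K\backslash G)=B_1$. It is orthogonal to $B_1$, since $B_1f\subset B$, and so it vanishes. Hence each $f'(g)$ is orthogonal to $M_N$, and $f'=0$. The isotypic components being finite-dimensional, $B=B(K,N,\beta)$.
\end{proof}

By Lemma \ref{normal}, the Hopf $*$-ideals of $Q^\psi$ correspond to the triples. We denote them by $I(K,N,\beta)$. The ideal $I_K$ corresponds to $N=1$, so $I_K\subset I(K,N,\beta)$.

The connected group $K^0$ centralizes $N$, and multiplies each $w_s$, $s\in N$, by roots of unity. So it acts trivially on $M_N$. Consequently the elements of $B(K,N,\beta)$, viewed in $Q$, are locally constant on $K$.

\section{Quantum subgroups of $G^\sigma$}

Now let $\sigma=\psi*\sigma_\theta$. The key step is the following rigidity property of traces. It is here that the irrationality of $\theta$ is needed.

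\begin{proposition}\label{trace}
Every tracial state $h$ on $Q^\sigma$ satisfies $h(x\cdot_\sigma y)=h(x\cdot_\psi y)$ for all $x,y\in Q$.
\end{proposition}

\begin{proof}
The group $\Phi=F\times F$ acts on $Q$ and on $Q^\theta$ by left and right translations. It permutes the degrees and preserves $\Theta$. By \cite[Proposition 3.2]{by}, the map $j(x)=x_2\otimes x_1|_F\otimes x_3|_F$ gives $*$-isomorphisms
\[
Q^\psi\simeq(Q\otimes\widetilde M)^\Phi,\qquad Q^\sigma\simeq(Q^\theta\otimes\widetilde M)^\Phi .
\]
Here $\widetilde M\simeq M\otimes M^{\rm op}$ is a matrix algebra carrying the regular representation of $\Phi$.

Let $C=(Q^\theta\otimes\widetilde M)\rtimes\Phi$ and $p=|\Phi|^{-1}\sum_{\gamma\in\Phi}\gamma$, so that $pCp\simeq Q^\sigma$. As in Section 2.3, the unitaries implementing $\Phi$ span $\widetilde M$. Hence $\widetilde M\rtimes\Phi\simeq\End(\widetilde M)$, and $p$ is a minimal projection of this subalgebra. So $C$ is a matrix algebra over $Q^\sigma$, and there is a positive trace $\tau$ on $C$ with $\tau(j(x)p)=h(x)$.

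Expanding $j(x)j(y)p$, we write $h(x\cdot_\sigma y)$ as a linear combination of terms
\[
e(\Theta(\alpha,\alpha'))\,\tau(ab\,W).
\]
Here $a,b\in Q$ are homogeneous of degrees $\alpha,\alpha'$, and $W=m\gamma$ with $m\in\widetilde M$ unitary and $\gamma\in\Phi$. The same combination without the phases is $h(x\cdot_\psi y)$. So it suffices to prove that
\begin{equation}\label{vanish}
\tau((a\times b)W)=0\quad\text{whenever }\Theta(\alpha,\alpha')\ne0 .
\end{equation}

The algebra $Q^\sigma$ is spanned by entries of unitary matrices, so the GNS representation of $\tau$ is bounded. We work in the von Neumann algebra that it generates. Let $\mathcal P$ and $\mathcal Z$ be the weak closures of $Q^\theta$ and of its degree zero part. Then $\mathcal Z$ is central in $\mathcal P$, and $\Ad W$ acts on both as $\gamma$.

For $z\in\mathcal Z$ and $x\in\mathcal P$, the trace property gives $\tau((z-\gamma(z))xW)=0$. Let $(1-q)\mathcal Z$, with $q$ a projection, be the weakly closed ideal generated by the elements $z-\gamma(z)$. Then $\tau(xW)=\tau(qxW)$, and $q\mathcal Z$ commutes with $W$. Homogeneous elements are normal, with modulus in $\mathcal Z$. Cut down by $q$ and by the supports of $a$ and $b$. We may then assume that $\mathcal Z$ commutes with $W$, and that $a=|a|u$ and $b=|b|v$ with $u,v$ unitary.

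Put $u_i=W^iuW^{-i}$. This is the phase of $\gamma^i(a)$, which has degree $\alpha_i=\gamma^i\alpha$. The phases obey the same commutation rules as the homogeneous elements; for instance $u_iv=e(2\Theta(\alpha_i,\alpha'))vu_i$. Put $z=|a||b|$ and $y=(a\times b)W=zuvW$. There are two cases.

\emph{Case 1: $\delta=\Theta(\alpha_i-\alpha_{i+1},\alpha')\ne0$ for some $i$.}
Let $y_k=u_i^kyu_i^{-k}$ for $k\in\mathbb Z$. Up to scalars of modulus one,
\[
y_k=z\,u_i^ku_{i+1}^{-k}\,uvW,\qquad y_ky_l^*=z^2u_i^{k-l}u_{i+1}^{l-k}.
\]
Conjugation by $v$ multiplies the last element by $e(2(l-k)\delta)$. This is different from $1$ for $k\ne l$, because $\delta$ is irrational. So the $y_k$ are pairwise orthogonal in $L^2(\tau)$. They all have the same norm and the same trace as $y$. Bessel's inequality gives $\tau(y)=0$.

\emph{Case 2: $\Theta(\alpha_i,\alpha')=\Theta(\alpha,\alpha')$ for all $i$.}
Let $d$ be the order of $\gamma$. The pointwise product $a\,\gamma(a)\cdots\gamma^{d-1}(a)$ is $\gamma$-invariant, so its phase $w$ is a unitary commuting with $W$. Its degree $\nu=\sum_{i<d}\alpha_i$ satisfies
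\[
d\,\Theta(\nu,\alpha)=\Theta(\nu,\nu)=0,\qquad \Theta(\nu,\alpha')=d\,\Theta(\alpha,\alpha').
\]
Hence $wyw^*=e(2d\,\Theta(\alpha,\alpha'))\,y$. The scalar is not $1$, so $\tau(y)=0$. This proves \eqref{vanish}.
\end{proof}

The next lemma explains condition \eqref{P}.

\begin{lemma}\label{poisson}
Let $K\subset G$ be a closed subgroup. Then $I_K$ is an ideal of $Q^\theta$ if and only if \eqref{P} holds. In that case, if $f\in Q$ is locally constant on $K$, then $f\times x\equiv x\times f\equiv fx$ modulo $I_K$ for all $x\in Q$.
\end{lemma}

\begin{proof}
Put $\{a,b\}=\Theta(\alpha,\alpha')ab$ on homogeneous elements. Up to a non-zero constant, this bracket is given by the bivector field $\theta^R-\theta^L$, the difference of the right and left invariant fields. Its value at $g$, translated to the identity on the right, is $\theta-\Ad_g\theta$. So \eqref{P} says that this field is tangent to $K$, or equivalently that $\{I_K,Q\}\subset I_K$. Below, $\int$ is the Haar integral of $K$.

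Suppose that $I_K$ is an ideal of $Q^\theta$. It is then a Hopf $*$-ideal, and the Haar state $\int$ of the quotient is a trace. So $\int ab=0$ whenever $\Theta(\alpha,\alpha')\ne0$, and $\int$ vanishes on all brackets. For $a\in I_K$ and $b,x\in Q$ we get
\[
\int\{a,b\}x=\int\{ax,b\}-\int a\{x,b\}=0 .
\]
Thus $\{a,b\}\in I_K$, and \eqref{P} holds.

Conversely, assume \eqref{P} and put $\theta'=\int(\theta-\Ad_k\theta)\,dk\in\Lambda^2\Lie K$. Since $\theta-\theta'$ is $K$-invariant, the bracket is given on $K$ by $\theta'^R-\theta'^L$. The Lie bracket $\Lambda^2\Lie G\to\Lie G$ kills $\theta$, hence also $\theta'$. Integration by parts on $K$ therefore gives $\int f\{a,b\}=0$ for every $f$ which is locally constant on $K$. Looking at homogeneous elements, we deduce that
\[
\int f\,(a\times b)=\int fab\qquad(a,b\in Q).
\]
For $f=1$, this shows that $\int$ is a trace on $Q^\theta$ whose bilinear form has radical $I_K$. So $I_K$ is an ideal. For general $f$ and all $a$,
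\[
\int a\,(x\times f)=\int a\times x\times f=\int(a\times x)f=\int axf .
\]
Hence $x\times f\equiv xf$, and in the same way $f\times x\equiv fx$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{form} we may assume that $\sigma=\psi*\sigma_\theta$.

Let $I$ be a Hopf $*$-ideal of $Q^\sigma$, and let $h$ be the Haar state of the quotient. By Proposition \ref{trace} and \eqref{rad}, $h$ is also a trace on $Q^\psi$, and $I$ is the radical of the form $h(x\cdot_\psi y)$. So $I$ is an ideal of $Q^\psi$. The other structure maps of $Q^\sigma$ and $Q^\psi$ coincide, so $I$ is a Hopf $*$-ideal of $Q^\psi$. Hence $I=I(K,N,\beta)$ for a unique triple.

It remains to show that $I=I(K,N,\beta)$ is an ideal of $Q^\sigma$ if and only if $K$ satisfies \eqref{P}. Put $B=B_I=B(K,N,\beta)$. The space $I_K$ is stable under left and right translations by $F$. So it is an ideal of $Q^\sigma$ if and only if it is an ideal of $Q^\theta$, that is, if and only if \eqref{P} holds.

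Suppose that $I$ is an ideal of $Q^\sigma$. By Section 2.3, $I_F$ is also a Hopf $*$-ideal of $Q^\sigma$. The conditions of Theorem \ref{tak} are stable under intersection, so
\[
B\cap\rep(F\backslash G)=\rep(K\backslash G)
\]
equals $B_{I'}$ for a Hopf $*$-ideal $I'$ of $Q^\sigma$. We have just seen that $I'$ is then a Hopf $*$-ideal of $Q^\psi$. Theorem \ref{tak}, applied to $Q^\psi$, gives $I'=I_K$. So \eqref{P} holds.

Suppose conversely that \eqref{P} holds. The elements of $B$, and their translates by $F$ on either side, are locally constant on $K$. By Lemma \ref{poisson}, for $b\in B$ and $x\in Q$,
\[
b\cdot_\sigma x\equiv b\cdot_\psi x,\qquad x\cdot_\sigma b\equiv x\cdot_\psi b\pmod{I_K}.
\]
We have $I=B^+\cdot_\psi Q\supset I_K$, and also $I=Q\cdot_\psi B^+$ by taking adjoints. Hence
\[
I=B^+\cdot_\sigma Q+I_K=Q\cdot_\sigma B^++I_K,
\]
and $I$ is a two-sided ideal of $Q^\sigma$. This proves the bijection.

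By Theorem \ref{tak}, the inclusion $H(K,N,\beta)\subset H(K',N',\beta')$ means that $B(K',N',\beta')\subset B(K,N,\beta)$. Comparing the scalar-valued elements and the values on $K$ gives the stated conditions, and these are clearly sufficient.

Finally, the dimension of the space of $H$-fixed vectors in $X$ is $\dim\Hom_G(X,B)$. By Frobenius reciprocity this is $\dim\Hom_K(X,M_N)$. Replacing $X$ by $X\otimes Y^*$ gives the last formula.
\end{proof}

\begin{remark}
The theorem also lists the quantum subgroups of any quantum group that embeds in some $G^\sigma$. This includes $SU_{-1}(2m)\subset U_{-1}(2m)\subset SU_{-1}(2m+1)$. It also includes every compact quantum group of Kac type with the fusion rules and dimensions of $SU(n)$. Indeed, its representation category is $\Rep SU(n)$ with the associator twisted by a 3-cocycle on $\mathbb Z/n$ (Kazhdan--Wenzl, Jordans; see \cite{ny2}). This cocycle becomes a coboundary on $\mathbb Z$. So the category receives a dominant unitary tensor functor from $\Rep U(n)$, and the quantum group embeds in a twist of $U(n)$.
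\end{remark}

\section{Application to $SU_{-1}(2m+1)$}

Let $P$ be a partition of $\{1,\dots,n\}$ into blocks of odd size. Let $\Gamma_P$ be the group of diagonal sign matrices with determinant $1$ on each block, and let $t_i\in\widehat\Gamma_P$ be the $i$-th entry. The product over the blocks of the bicharacters of \cite[Section 4]{by} is a cocycle $\psi_P$ on $\rep(\Gamma_P)$ whose Galois algebra is a matrix algebra. The sign $\psi_P(t_i,t_k)/\psi_P(t_k,t_i)$ is $-1$ exactly when $i,k$ are distinct and in the same block. For the partition with one block, $SU(n)^{\psi_P}=SU_{-1}(n)$ and $K^{\psi_P}=K_{-1}$.

Say that a closed subgroup $K\subset U(n)$ \textbf{respects} $P$ if it permutes the coordinate subspaces given by the blocks. Equivalently, $u_{ij}u_{kl}=0$ on $K$ whenever exactly one of the pairs $(i,k)$, $(j,l)$ lies within a block.

\begin{lemma}\label{refine}
Let $P'$ refine $P$, both with blocks of odd size, and let $K\supset\Gamma_P$ respect both. Then $K^{\psi_P}=(K')^{\psi_{P'}}$ for a closed subgroup $K'\subset U(n)$ which contains $\Gamma_{P'}$ and respects $P'$.
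\end{lemma}

\begin{proof}
Consider the bicharacter $\chi=\psi_P\psi_{P'}^{-1}$ of $\widehat\Gamma_P$. Put $\epsilon(i,k)=-1$ if $i,k$ are in the same block of $P$ and in different blocks of $P'$, and $\epsilon(i,k)=1$ otherwise. In $\rep(K)^\chi$, the element $u_{ij}$ commutes with $u_{kl}$ and with $u_{kl}^*$ up to the sign $\epsilon(i,k)\epsilon(j,l)$. Since $K$ respects both partitions, the products vanish when this sign is $-1$.

So $\rep(K)^\chi$ is commutative, and equals $\rep(K')$ for a closed subgroup $K'\subset U(n)$. This group contains $\Gamma_P$, because $\rep(\Gamma_P)^\chi=\rep(\Gamma_P)$. It respects $P'$, because twisting by $\chi$ only rescales the products $u_{ij}u_{kl}$. Twisting further by $\psi_{P'}$ gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{odd}]
(1) Write $H=H(K,N,\beta)\subset K_{-1}$. If $N=1$, then $H=K_{-1}$. Otherwise $N$ is not scalar, since $n$ is odd. So $\C^n$ has at least two $N$-isotypic components. They are coordinate subspaces, and $K$ permutes them. If it did so transitively, they would be lines, since $n$ is prime, and $K_{-1}$ would be classical by Lemma \ref{refine}. So $K$ preserves a proper non-zero coordinate subspace, and so does $H$.

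(2) We prove the assertion for every irreducible $H\subset L^{\psi_P}$, where $L\subset U(n)$ contains $\Gamma_P$ and respects $P$. We use descending induction on the number of blocks. By Theorem \ref{main}, $H=H(K,N,\beta)\subset K^{\psi_P}$, and $K$ is irreducible. If $N=1$, then $H=K^{\psi_P}$ and we are done. This covers the partition into singletons.

If $N\ne1$, let $P'$ be the common refinement of $P$ and of the partition given by the $N$-isotypic components. A non-trivial element of $\Gamma_P$ is non-scalar on some block, so $P'\ne P$. The group $K$ respects $P'$, and permutes its blocks transitively. The blocks therefore have a common size, which divides $n$ and so is odd. Lemma \ref{refine} gives $H\subset(K')^{\psi_{P'}}$, and the induction hypothesis applies.
\end{proof}

\end{document}
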